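\documentclass[11pt, reqno]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{A self-affine carpet with no ergodic measure of full dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a self-affine carpet in the plane, generated by diagonal matrices and satisfying the strong separation condition, on which every ergodic invariant measure has dimension strictly smaller than the Hausdorff dimension of the carpet. This answers the planar case of the question of whether self-affine sets and expanding repellers carry measures of full dimension, which remained open after Das and Simmons found a counterexample in $\mathbb{R}^3$.

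The obstruction is different from theirs: the supremum of the dimensions of the ergodic measures is not attained. This is caused by a first order phase transition, produced by exact overlaps in one projection of the carpet.
\end{abstract}

\maketitle

\section{Introduction: measures of full dimension}

Let $\{f_i\}_{i\in\mathcal I}$ be a finite family of invertible affine contractions of $\mathbb R^d$, that is, an affine \emph{iterated function system} (IFS). Its \emph{attractor} is the non-empty compact set $F$ with $F=\bigcup_i f_i(F)$. The \emph{strong separation condition} (SSC) holds if this union is disjoint. Write $\Sigma=\mathcal I^{\mathbb N}$ and let $\pi\colon\Sigma\to F$ be the coding map
\[
\pi(i_1i_2\ldots)=\lim_{k\to\infty}f_{i_1}\circ\cdots\circ f_{i_k}(0).
\]
By an \emph{ergodic measure on $F$} we mean a measure $\nu=\mu\circ\pi^{-1}$, where $\mu$ is an ergodic shift invariant probability measure on $\Sigma$. Under the SSC these are precisely the ergodic invariant measures of the expanding map which equals $f_i^{-1}$ on $f_i(F)$. Put
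\[
\dim_{\mathrm H}\nu=\inf\{\dim_{\mathrm H}E: E\text{ is Borel and }\nu(E)=1\}.
\]
We say that $\nu$ has \emph{full dimension} if $\dim_{\mathrm H}\nu=\dim_{\mathrm H}F$.

For conformal repellers an ergodic measure of full dimension is supplied by the thermodynamic formalism. Whether one exists without conformality is an old problem, see Kenyon and Peres~\cite{KP}, Gatzouras and Peres~\cite{GP} and Peres and Solomyak~\cite{PS}. Das and Simmons~\cite{DS} gave a negative answer for $d\geq3$ and left the case $d=2$ open. Fraser and Kolossv\'ary~\cite{FK} found a planar dimension gap for the Assouad dimension of self-affine measures, and recorded in \cite[Section 2.1]{FK} that the problem for the Hausdorff dimension of carpets was unresolved.

We show that the answer is negative in the plane as well, see Theorem~\ref{thm:main}. The example satisfies the SSC, its matrices are diagonal and rational, and all of them contract more strongly in the vertical direction. The main difficulty is that its horizontal projection has exact overlaps of unbounded range, which we cannot count exactly. We show that they cause no more loss of entropy than the pigeonhole principle forces (Proposition~\ref{prop:entropy}). A fluctuation estimate for random walks turns this into a constraint on any measure of maximal dimension (Proposition~\ref{prop:mean}), and the parameters are chosen so that the constraint cannot be met.

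\section{Main results: a counterexample in the plane}

\subsection{Earlier work and our model}\label{sec:model}

As in~\cite{FK}, a \emph{self-affine carpet} is the attractor of a planar affine IFS with diagonal linear parts. A Bernoulli measure of full dimension exists on the carpets of Bedford~\cite{Be}, McMullen~\cite{Mc}, Lalley and Gatzouras~\cite{LG} and Bara\'nski~\cite{Ba}. In all of these, the relevant projections of any two first level rectangles either coincide or have disjoint interiors. Ergodic measures of full dimension also exist on compact invariant sets of expanding diagonal toral endomorphisms~\cite{KP}, on certain overlapping carpets with a common linear part~\cite{FH}, and for almost all translations when the matrices have small norm~\cite{Ka}. Barral and Feng~\cite{BF1} showed that they need not be unique.

Our carpet has maps of three \emph{types} $j\in\{1,2,3\}$. Fix $0<\eta<1/100$ and consider the exponents
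\[
\begin{array}{c|cccc}
j& e_j& z_j&\sigma_j\coloneqq z_j-e_j& b_j\coloneqq4(2-z_j)\\ \hline
1&1.2&1.1&-0.1&3.6\\
2&0.7&0.9&0.2&4.4\\
3&0.9&0.9&0&4.4
\end{array}
\]
together with
\begin{equation}\label{eq:ell}
\ell_j\coloneqq\tfrac32b_j+\tfrac72\sigma_j-4(1+\eta)^2 .
\end{equation}
Note that $\ell_j>0$ and $e_j+\ell_j<b_j$. Let $p$ be a large prime, let $q$ be a prime with $p^2<q<2p^2$, and set
\[
m_j=\lfloor p^{e_j}\rfloor,\qquad n_j=\lfloor p^{\ell_j}\rfloor,\qquad \lambda_j^{(2)}=1/\lfloor p^{b_j}\rfloor .
\]
For a \emph{digit} $d\in\{0,\ldots,m_j-1\}$ define
\[
\varphi_{1,d}(x)=\frac{px+d}{q}\qquad\text{and}\qquad\varphi_{j,d}(x)=\frac{x+d}{p}\quad(j=2,3).
\]
These maps send $[0,1]$ into itself. We write $\lambda_j^{(1)}$ for their contraction ratios. Let $\mathcal I$ be the set of integer triples $i=(j,d,c)$ with $j\in\{1,2,3\}$, $0\leq d<m_j$ and $0\leq c<n_j$, and let
\begin{equation}\label{eq:ifs}
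f_i(x,y)=\big(\varphi_{j,d}(x)+j\sqrt2,\ \lambda^{(2)}_jy+y_i\big).
\end{equation}
For large $p$ we have $\sum_jm_jn_j\lambda_j^{(2)}<1$. We can therefore choose rationals $y_i$ such that the intervals $y_i+[0,\lambda_j^{(2)}]$ are pairwise disjoint subsets of $(0,1)$. The maps $f_i$ then send $[0,6]\times[0,1]$ onto pairwise disjoint rectangles in its interior. In particular, the SSC holds.

\subsection{Main result}

\begin{thm}\label{thm:main}
Let $\eta>0$ be sufficiently small, let $p$ be sufficiently large in terms of $\eta$, and let $F$ be the attractor of~\eqref{eq:ifs}. For every ergodic measure $\nu$ on $F$ there is an ergodic measure $\nu'$ on $F$ with
\[
\dim_{\mathrm H}\nu<\dim_{\mathrm H}\nu'\leq\dim_{\mathrm H}F .
\]
In particular, $F$ is a self-affine carpet which satisfies the SSC and has no ergodic measure of full dimension.
\end{thm}

The proof shows that the supremum of $\dim_{\mathrm H}\nu$ tends to $3/2-2\eta$ as $p\to\infty$. Applying $f_i^{-1}$ on the rectangle $f_i([0,6]\times[0,1])$ gives the following.

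\begin{cor}
There is a piecewise affine expanding map in the plane whose repeller is conjugate to a full shift on finitely many symbols and carries no ergodic invariant measure of full dimension.
\end{cor}

So existence fails in the lowest dimension in which a repeller can be non-conformal. On the sponge of Das and Simmons the ergodic measures do have a largest dimension, and a non-invariant measure exceeds it. Here there is no largest one.

Exact overlaps in the projection are essential. Suppose that a carpet satisfies the SSC, that all its maps contract more strongly in the vertical direction, and that their horizontal parts have no exact overlaps. Combining~\eqref{eq:LY} below with the recent solution of the exact overlaps conjecture on the line~\cite{KK,OA} gives a Bernoulli measure whose dimension is the affinity dimension, and is therefore full. For diagonal systems without exact overlaps, see also Rapaport~\cite{Ra}. Our construction also relies on having two different horizontal contraction ratios.

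\begin{ques}
Does a planar self-affine set with the SSC have an ergodic measure of full dimension when all of its maps have the same linear part?
\end{ques}

\subsection{Why the supremum is missed: an outline}

This subsection is informal. Think of a letter of type $1$ as an opening bracket, and of the other letters as closing brackets. If a correctly bracketed word has $N$ pairs, then the corresponding composition of the maps $\varphi_{j,d}$ is one of only $q^N$ maps. A pair of types $(1,2)$ offers about $p^{-1/10}q$ choices of digits and so leaves room. A pair $(1,3)$ offers about $p^{1/10}q$ choices and needs room. Room can only be passed outwards, to enclosing pairs. An efficient word must therefore satisfy a ballot condition along every branch of its tree of brackets.

This makes long bracketed words so costly that, for a measure of maximal dimension, their mean length is bounded by an absolute constant. However, the vertical parameters are tuned so that a measure of nearly maximal dimension has only about a proportion $10\eta$ of its letters outside brackets. For small $\eta$ these two requirements are incompatible.

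This mechanism is modelled on parking on trees, where fully parked trees have counting exponent $5/2$ (see Chen~\cite{Ch}), and on pinning models, where a finite mean excursion length gives a first order transition (see~\cite{Gi}). No results from these theories are used. Sections~\ref{sec:trees}--\ref{sec:mean} contain the symbolic arguments, and the theorem is proved in Section~\ref{sec:proof}. Throughout, $H$ denotes Shannon entropy.

\section{Describing the overlaps: trees and frames}\label{sec:trees}

The \emph{shape} of a word over $\mathcal I$ is its sequence of types. The \emph{height} of a shape is the number of its $1$s minus the number of its other letters. A \emph{tree} is a non-empty shape of height $0$ whose proper non-empty prefixes have positive height. A \emph{forest} is a possibly empty concatenation of trees. Thus the trees are exactly the shapes $1\tau j$ with $\tau$ a forest and $j\in\{2,3\}$.

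A \emph{block} is a word whose shape is either a tree or one of the single letters $2$, $3$. No block shape is a proper prefix of another. For a shape $\tau$ of length $|\tau|$ and a string of digits $\bd$ for it, write $\varphi_{\tau,\bd}=\varphi_{\tau_1,d_1}\circ\cdots\circ\varphi_{\tau_{|\tau|},d_{|\tau|}}$.

\begin{lma}\label{lem:values}
Put $Q_\tau=q^{|\tau|/2}$ if $\tau$ is a forest, and $Q_\tau=p$ if $\tau\in\{2,3\}$.
\begin{enumerate}
\item For such $\tau$ we have $\varphi_{\tau,\bd}(x)=(x+T)/Q_\tau$ for an integer $0\leq T<Q_\tau$, called the value of the word.
\item The horizontal part of the map associated with a block depends only on its shape and value. The horizontal maps associated with the distinct pairs $(\tau,T)$ freely generate a free semigroup.
\end{enumerate}
\end{lma}

\begin{proof}
Concatenating forests $\tau,\tau'$ with values $T,T'$ gives the value $TQ_{\tau'}+T'$. Enclosing $\tau$ by letters with digits $d,d'$ gives the value $dQ_\tau+pT+d'$. Part (1) follows by induction, the bounds on $T$ holding because $[0,1]$ is mapped into itself.

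The horizontal part of a word of any shape $\tau$ is $\varphi_{\tau,\bd}+\sqrt2\,L(\tau)$, where
\[
L(\tau)=\sum_{k=1}^{|\tau|}\tau_k\,\lambda^{(1)}_{\tau_1}\cdots\lambda^{(1)}_{\tau_{k-1}}\in\mathbb Q .
\]
Since $\sqrt2$ is irrational, this map determines both $L(\tau)$ and $\varphi_{\tau,\bd}$. All the ratios are at most $1/p$, so $\tau_1=\lfloor L(\tau)\rfloor$, and inductively $L(\tau)$ determines $\tau$. If the word is a concatenation of blocks, then $\tau$ determines their shapes. Their values can then be read off from $\varphi_{\tau,\bd}(0)$ as the digits of a mixed radix expansion.
\end{proof}

Let $N_\tau(T)$ be the number of digit strings for $\tau$ with value $T$. Given $0<\theta<1$ and weights $w_1,w_2,w_3>0$, let $w(\tau)=\prod_kw_{\tau_k}$ and
\begin{equation}\label{eq:W}
W(\tau)\coloneqq w(\tau)\sum_TN_\tau(T)^\theta .
\end{equation}
Sums of this kind are familiar from the weighted thermodynamic formalism~\cite{KP,BF2}. If $\tau$ is a random block shape with $\E|\tau|<\infty$, and $\bd$ is a random digit string for it with value $T$, then
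\begin{equation}\label{eq:gibbs}
\begin{split}
H(\tau)+\E\log w(\tau)&+\theta H(\bd\mid\tau)+(1-\theta)H(T\mid\tau)\\
&\leq H(\tau)+\E\log W(\tau)\leq\log\sum_{\tau'}W(\tau'),
\end{split}
\end{equation}
where the sum is over the possible values $\tau'$ of $\tau$. Indeed, the last two terms on the left add up to at most $H(T\mid\tau)+\theta\,\E\log N_\tau(T)$, and one applies Jensen's inequality twice. The first inequality is an equality if, given $\tau$, the value $T$ is chosen with probability proportional to $N_\tau(T)^\theta$ and $\bd$ is uniform given $T$. The second is an equality if and only if the law of $\tau$ is proportional to $W$ on its support.

A \emph{frame} is a triple $s=(\tau',\tau'',j)$, where $\tau',\tau''$ are forests and $j\in\{2,3\}$. Placing $s$ around a forest $\tau$ produces the tree $1\tau'\tau\tau''j$. Put
\[
U_s=qQ_{\tau'},\qquad V_s=Q_{\tau''},\qquad Q_s=U_sV_s,\qquad w(s)=w(1\tau'\tau''j).
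\]
Suppose that the letters $1$ and $j$ have digits $d$ and $d'$, and that $\tau',\tau''$ have values $T',T''$. The left part $1\tau'$ and the right part $\tau''j$ then give the maps
\[
x\mapsto\frac{px+u}{U_s}\quad\text{and}\quad x\mapsto\frac{x+v}{pV_s},\qquad\text{where } u=dQ_{\tau'}+pT',\quad v=pT''+d' .
\]
We call $a=(u,v)$ a \emph{filling} of $s$. Since $p$ is invertible modulo $Q_{\tau'}$, the number $u$ determines $(d,T')$. Also $v$ determines $(T'',d')$. So $a$ arises from exactly $N_s(a)\coloneqq N_{\tau'}(T')N_{\tau''}(T'')$ digit strings.

Now nest filled frames $s_1,s_2,\ldots$, with $s_1$ outermost. The left and right parts of $s_{k+1},\ldots,s_m$ compose to
\[
x\mapsto\frac{p^{m-k}x+u_{k,m}}{U_{k,m}}\qquad\text{and}\qquad x\mapsto\frac{x+v_{k,m}}{p^{m-k}V_{k,m}},
\]
where $U_{k,m}=U_{s_{k+1}}\cdots U_{s_m}$ and $V_{k,m}=V_{s_{k+1}}\cdots V_{s_m}$ are powers of $q$. Both maps send $[0,1]$ into itself, and so
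\begin{align}
u_{0,m}&=U_{k,m}u_{0,k}+p^ku_{k,m},& 0&\leq u_{k,m}\leq U_{k,m}-p^{m-k},\label{eq:left}\\
v_{0,m}&=v_{0,k}+p^kV_{0,k}v_{k,m},& 0&\leq v_{k,m}<p^{m-k}V_{k,m}.\label{eq:right}
\end{align}
Given the frames, $u_{0,m}$ determines $u_m,\ldots,u_1$: take $k=m-1$ in~\eqref{eq:left}, reduce modulo $U_{s_m}$, and repeat. By~\eqref{eq:right}, $v_{0,m}$ determines $v_1,\ldots,v_m$. Finally, placing $s_1,\ldots,s_m$ around a forest $\tau_0$ with value $T_0$ produces the value
\begin{equation}\label{eq:total}
T=v_{0,m}+V_{0,m}\big(p^mT_0+Q_{\tau_0}u_{0,m}\big).
\end{equation}

\section{The entropy of nested frames}\label{sec:entropy}

Let $(s_i,u_i,v_i)_{i\geq1}$ be independent and identically distributed (i.i.d.) filled frames taking finitely many values. Assume that $u_i$ and $v_i$ are conditionally independent given $s_i$. Write
\[
h=H(u_1,v_1\mid s_1)\qquad\text{and}\qquad\chi=\E\log Q_{s_1}.
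\]
Given the frames, the value of $n$ nested frames can have entropy at most about $n\min\{h,\chi\}$. We show that this bound is achieved.

\begin{prop}\label{prop:entropy}
For every $\varepsilon>0$ there is a bounded random integer $J\geq0$, independent of the filled frames, with the following property. Let $T_n$ be the value obtained by placing the first $n$ filled frames around the forest $(12)^J$ with all digits $0$. Then for infinitely many $n$,
\[
H(T_n\mid s_1,\ldots,s_n,J)\geq n\big(\min\{h,\chi\}-\varepsilon\big).
\]
\end{prop}

We study the left parts in $\mathbb R$, the right parts in the $q$-adic field $\mathbb Q_q$, and their interaction modulo powers of $p$. The first two tasks are handled by the next lemma. Over $\mathbb R$ it is essentially the random version of Hochman's theorem~\cite{Ho} due to Saglietti, Shmerkin and Solomyak~\cite{SSS}. We give one proof for both fields. The idea of collecting many independent contributions at a common scale is borrowed from the variance summation method of Kittle and Kogler, compare~\cite{KK,OA}.

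\begin{lma}\label{lem:local}
Let $\mathbb K$ be $\mathbb R$ or $\mathbb Q_q$. Let $(s_i,c_i)_{i\geq1}$ be i.i.d.\ with finitely many values, where $c_i\in\mathbb K$, and write $\bs=(s_i)_{i\geq1}$. Let $r_i=r(s_i)\in\mathbb K$ satisfy $0<|r_i|\leq1$, with $|r_i|<1$ if $\mathbb K=\mathbb R$. Put
\[
R_n=r_1\cdots r_n,\quad Y_n=\sum_{i=1}^nR_{i-1}c_i,\quad h_0=H(c_1\mid s_1),\quad \chi_0=-\E\log|r_1| .
\]
Suppose there is $C$ such that, for all $n$ and $\bs$, distinct possible strings $c_1\ldots c_n$ give values of $Y_n$ at distance at least $e^{-Cn}$. Let $Y_n'$ be a conditionally independent copy of $Y_n$ given $\bs$. Then for every $\varepsilon>0$, with probability tending to $1$,
\[
\PP\big(|Y_n'-Y_n|\leq|R_n|\ \big|\ \bs,Y_n\big)\leq e^{-n(\min\{h_0,\chi_0\}-\varepsilon)} .
\]
\end{lma}

\begin{proof}
We may assume that $\chi_0>0$, so that $Y=\lim Y_n$ exists almost surely. Let $B=2$ if $\mathbb K=\mathbb R$ and $B=q$ otherwise. Let $\cD_k$ be the partition of $\mathbb K$ into dyadic intervals, respectively balls, of diameter $B^{-k}$. We write $H(X;\cD_k)$ for the entropy of the cell containing $X$, and similarly for conditional entropies. Put $k_n=\lfloor\chi_0n/\log B\rfloor$ and $E_n=H(Y_n;\cD_{k_n}\mid\bs)$. We first prove that
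\begin{equation}\label{eq:En}
\liminf_{n\to\infty}E_n/n\geq\min\{h_0,\chi_0\}.
\end{equation}
We may suppose that $E_n\leq(h_0-3\delta)n$ for some $\delta>0$ and all $n$ in an infinite set $\mathcal N$. We will deduce that $E_n\geq\chi_0n-o(n)$.

\emph{Step 1: one pair of nearby values.} Let $n\in\mathcal N$ be large. Given $\bs$, the entropy of $Y_n$ at level $\lceil(\chi_0+\delta)n/\log B\rceil$ is at most $(h_0-2\delta)n+O(1)$. By the separation assumption, it equals $h_0n$ at some level of size $O(n)$. Hence, for a large constant $L$, there is a level $D_n\geq(\chi_0+\delta)n/\log B$ with
\[
H(Y_n;\cD_{D_n+L}\mid\cD_{D_n},\bs)\geq2 .
\]
Generate $c_1\ldots c_n$ by the following experiment. Draw $s_1,\ldots,s_n$ and the cell of $\cD_{D_n}$ containing $Y_n$. Then draw two independent strings from the conditional law, and select one by tossing a fair coin. The two candidates for $Y_n$ are within $B^{-D_n}$ of each other. Call the experiment \emph{successful} if they are more than $B^{-D_n-L}$ apart. If it is not, then one candidate confines the other to at most three cells of $\cD_{D_n+L}$. Therefore
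\[
2\leq\log6+\PP(\text{success})\,L\log B,
\]
and the probability of success is at least a constant $c>0$ independent of $n$.

\emph{Step 2: many pairs at one scale.} Fix a large $K$. Choose $n_K<\cdots<n_1$ in $\mathcal N$, with $n_K$ large and each term sufficiently large in terms of the smaller ones. Given $k\geq D_{n_1}$, mark $K$ successive stretches of indices. The $l$-th stretch has length $n_l$. It starts just after the first time $i$, not earlier than the end of the previous stretch, at which $|R_i|\leq B^{D_{n_l}-k}$. These are stopping times for $\bs$, so the experiment can be run independently on each stretch.

With probability at least $1-1/K$, the product of the $|r_i|$ over the $l$-th stretch is at least $e^{-(\chi_0+\delta/2)n_l}$ for every $l$. Let $r_{\min}$ be the least value of $|r_1|$. On this event, by induction on $l$, the $l$-th stretch starts with $|R_i|\geq r_{\min}B^{D_{n_l}-k}$ and ends with $|R_i|\geq r_{\min}e^{\delta n_l/2}B^{-k}$. For $l<K$ the latter bound exceeds $B^{D_{n_{l+1}}-k}$, which continues the induction.

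Condition on everything except the coins of the successful experiments. Outside an event whose probability tends to $0$ as $K\to\infty$, we then have
\begin{equation}\label{eq:coins}
Y=y_0+\sum_{l=1}^{K'}\epsilon_lx_l,\qquad \frac{cK}{2}\leq K'\leq K,\qquad r_{\min}B^{-k-L}\leq|x_l|\leq B^{-k},
\end{equation}
with fixed $y_0,x_l$ and independent fair bits $\epsilon_l$. We claim that, given $\varepsilon>0$, for all large $K$ there is an integer $k_0$, independent of $k$, such that every such sum satisfies
\[
H(Y;\cD_{k+k_0+1}\mid\cD_{k+k_0})\geq(1-\varepsilon)\log B .
\]

If $\mathbb K=\mathbb R$, the Berry--Esseen theorem shows that the distribution function of $2^kY/\sqrt K$ is uniformly close to that of a Gaussian whose variance lies in a fixed compact subset of $(0,\infty)$. It suffices to take $2^{-k_0}$ to be a small multiple of $\sqrt K$.

If $\mathbb K=\mathbb Q_q$, fix $k_0$ with $q^{-k_0}\leq r_{\min}q^{-L}$. The $x_l$ lie in boundedly many classes modulo $q^{k+k_0+1}$, so one class occurs at least a constant times $K$ times. The corresponding terms have a nearly uniform sum in the subgroup generated by that class, and this subgroup contains $q^{k+k_0}$. Thus $Y$ modulo $q^{k+k_0+1}$ takes boundedly many values and its law is nearly invariant under adding $q^{k+k_0}$. This proves the claim.

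Conditioning does not increase entropy. Hence, for a suitable $K$ and all large $k$,
\[
H(Y;\cD_{k+1}\mid\cD_k,\bs)\geq(1-\varepsilon)^2\log B .
\]
Sum this over $k<k_n$. As $|Y-Y_n|=O(|R_n|)$ and $\E\big|\log|R_n|+\chi_0n\big|=o(n)$, replacing $Y$ by $Y_n$ changes the entropy at level $k_n$ by $o(n)$. Since $\varepsilon$ is arbitrary, \eqref{eq:En} follows.

\emph{Step 3: from entropy to probability.} Let $e^{-I_n}$ be the conditional probability, given $\bs$, of the cell of $\cD_{k_n}$ containing $Y_n$. Then $0\leq I_n=O(n)$. In probability, $I_n\leq h_0n+o(n)$ by the law of large numbers, and $I_n\leq\chi_0n+o(n)$ because only $O(e^{\chi_0n})$ cells occur. Since $\E I_n=E_n$, \eqref{eq:En} shows that $I_n/n\to\min\{h_0,\chi_0\}$ in probability.

Take the total conditional mass of the cells within distance $e^{-(\chi_0-\varepsilon/3)n}$ of the cell of $Y_n$, and divide it by $e^{-I_n}$. This ratio has expectation $O(e^{\varepsilon n/3})$, because each cell is counted that many times. Markov's inequality and $|R_n|=e^{-\chi_0n+o(n)}$ complete the proof.
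\end{proof}

\subsection{Proof of Proposition~\ref{prop:entropy}}

We average over the multiplier $Q_{\tau_0}$ in~\eqref{eq:total}. This is a $p$-adic form of Kaufman's proof of the projection theorem~\cite{Kf}. As in Host~\cite{Hs}, we use the elementary fact that the order of $q$ modulo $p^k$ is at least $p^k/C_1$ for all $k$, where $C_1=C_1(p,q)$.

Fix a large $m$. Let $J$ be uniform on one period of $q$ modulo $p^m$, and let $n$ be a multiple of $m$. All entropies below are conditional on $\bs$ and $J$. Consider the outermost $m$ frames. Abbreviate $u=u_{0,m}$, $v=v_{0,m}$, $V=V_{0,m}$ and $Q=Q_{\tau_0}$, where $\tau_0$ is the forest that they enclose. Modulo $p^m$, the number $Q$ is uniform on the group generated by $q$ and is independent of the filled frames. Write $v=\zeta+Vy$ with $0\leq\zeta<V$ and $0\leq y<p^m$, and put
\[
\xi=\lfloor u/p^m\rfloor,\qquad\omega=(y+Qu)\bmod p^m .
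\]
By~\eqref{eq:total}, $T_n$ determines $\zeta$ and $y+p^mT_0+Qu$. Since $0\leq y+p^mT_0<p^mQ$, it determines $\omega$ and leaves at most two possibilities for $\xi$. So the entropy of the first $m$ fillings given $T_n$ is at most
\[
mh-H(\xi,\zeta,\omega)+\log2 .
\]
Once these fillings are known, $T_n$ determines $T_0$, and the same argument applies to the next $m$ frames. The chain rule gives
\begin{equation}\label{eq:chain}
H(T_n)\geq\frac nm\big(H(\xi,\zeta,\omega)-\log2\big).
\end{equation}

Let primes refer to a conditionally independent copy of the first $m$ fillings given $\bs$, with the same $Q$. For $0\leq k\leq m$, put
\[
G_k=\PP\big(\xi'=\xi,\ \zeta'=\zeta,\ u'\equiv u\text{ and }y'\equiv y\bmod p^k\ \big|\ \bs,u,v\big).
\]
If $\gcd(u'-u,p^m)=p^k$, then $\omega'=\omega$ forces $y'\equiv y$ modulo $p^k$ and determines $Q$ modulo $p^{m-k}$. Averaging over $J$,
\begin{equation}\label{eq:collide}
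\PP\big((\xi',\zeta',\omega')=(\xi,\zeta,\omega)\ \big|\ \bs,u,v\big)\leq C_1\sum_{k=0}^mp^{-(m-k)}G_k .
\end{equation}

Suppose that the event defining $G_k$ occurs. By~\eqref{eq:left}, $p^k$ divides $u'_{0,k}-u_{0,k}$. If this difference were non-zero, we would have
\[
|u'-u|\geq p^kU_{k,m}-p^k(U_{k,m}-p^{m-k})=p^m,
\]
contradicting $\xi'=\xi$. Hence $u'_{0,k}=u_{0,k}$ and $|u'_{k,m}-u_{k,m}|<p^{m-k}$. Also $v'\equiv v$ modulo $p^kV$. So~\eqref{eq:right} gives $v'_{0,k}=v_{0,k}$ and $v'_{k,m}\equiv v_{k,m}$ modulo $V_{k,m}$. In particular, the first $k$ fillings of the two copies agree.

The conditions on the other $m-k$ fillings are estimated by Lemma~\ref{lem:local}, applied twice.
\begin{itemize}
\item In $\mathbb R$, take $r_i=p/U_{s_i}$ and $c_i=u_i/U_{s_i}$, so that $Y_m=u_{0,m}/U_{0,m}$. The entropy and exponent are $h_L=H(u_1\mid s_1)$ and $\chi_L=\E\log U_{s_1}-\log p$.
\item In $\mathbb Q_q$, take $r_i=pV_{s_i}$ and $c_i=v_i$, so that $Y_m=v_{0,m}$. The entropy and exponent are $h_R=H(v_1\mid s_1)$ and $\chi_R=\E\log V_{s_1}$.
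\end{itemize}
The separation hypothesis holds because distinct strings give distinct integers $u_{0,m}$, respectively $v_{0,m}$, and these integers and $U_{0,m}$ are at most $e^{O(m)}$.

Let $g=\min\{h_L,\chi_L\}+\min\{h_R,\chi_R\}$ and fix $\delta>0$. By Lemma~\ref{lem:local} and the law of large numbers, with probability tending to $1$ as $m\to\infty$,
\[
G_k\leq\exp\big(-kh-(m-k)g+O(\delta m)\big)\qquad\text{for all }0\leq k\leq m .
\]
Indeed, $G_k$ is non-increasing in $k$, so it is enough to consider the boundedly many $k$ of the form $\lfloor i\delta m\rfloor$.

Next, $g+\log p\geq\min\{h,\chi\}$. If $g=\chi_L+\chi_R$, this holds because $g+\log p=\chi$. Otherwise it follows from $h=h_L+h_R$ together with $h_L\leq\chi_L+\log p$ and $h_R\leq\chi_R+\log p$. Thus, with probability tending to $1$, the right hand side of~\eqref{eq:collide} is at most $\exp(-m\min\{h,\chi\}+O(\delta m))$.

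By Jensen's inequality in $J$, the entropy $H(\xi,\zeta,\omega)$ is at least the expectation of minus the logarithm of the left hand side of~\eqref{eq:collide}. Hence $H(\xi,\zeta,\omega)\geq m\min\{h,\chi\}-o(m)$. Taking $m$ large in~\eqref{eq:chain} proves the proposition.\qed

\section{Trees have bounded mean length}\label{sec:mean}

Recall $W$ from~\eqref{eq:W}. For $j\in\{2,3\}$ and $0\leq\kappa\leq1$, let
\[
c_j(\kappa)=w_1w_j\,q^{1-\kappa}(m_1m_j)^\kappa .
\]
We take $p$ large enough that $|\log(q/(m_1m_j))|>1$ for $j=2,3$.

\begin{prop}\label{prop:mean}
There is an absolute constant $C_0$ with the following property. Let $0<\theta\leq1/2$ and $w_1,w_2,w_3>0$. Assume that $\sum_{\tau\text{ tree}}W(\tau)\leq1$ and that
\begin{equation}\label{eq:window}
\max\{c_2(\kappa),c_3(\kappa)\}>1\qquad\text{for all }\kappa\in[0,1]\setminus[0.85,0.9].
\end{equation}
Then
\[
\sum_{\tau\text{ tree}}W(\tau)\leq\frac12\qquad\text{and}\qquad\sum_{\tau\text{ tree}}|\tau|\,W(\tau)\leq C_0 .
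\]
\end{prop}

For $\kappa\in[\theta,1]$, a forest $\tau$ and a frame $s$, define
\[
W_\kappa(\tau)=w(\tau)Q_\tau^{1-\kappa}\Big(\sum_TN_\tau(T)^{\theta/\kappa}\Big)^{\kappa},\qquad
W_\kappa(s)=w(s)Q_s^{1-\kappa}\Big(\sum_aN_s(a)^{\theta/\kappa}\Big)^{\kappa}.
\]
Let $P_s$ be the law on the fillings of $s$ which is proportional to $N_s(a)^{\theta/\kappa}$. The left and right parts of a filling are independent under $P_s$.

\begin{lma}\label{lem:kappa}
If $\sum_{\tau\text{ tree}}W(\tau)\leq1$, then there is $\kappa\in[\theta,1]$ such that $\sum_sW_\kappa(s)\leq1$, where the sum is over all frames.
\end{lma}

\begin{proof}
By compactness it suffices to treat the sum $M(\kappa)$ over an arbitrary non-empty finite set of frames. Let $\kappa$ minimise $M$ on $[\theta,1]$. Choose a frame $s$ from the finite set with probability $W_\kappa(s)/M(\kappa)$, and then a filling $a$ with law $P_s$. With $h$ and $\chi$ as in Section~\ref{sec:entropy}, direct calculation gives $(\log M)'(\kappa)=h-\chi$ and
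\[
\log M(\kappa)=H(s)+\E\log w(s)+\theta\,\E\log N_s(a)+\kappa h+(1-\kappa)\chi .
\]
By minimality, either $h=\chi$, or $h<\chi$ and $\kappa=1$, or $h>\chi$ and $\kappa=\theta$. In each case
\[
\kappa h+(1-\kappa)\chi=\theta h+(1-\theta)\min\{h,\chi\}.
\]

Let $\tau$ be the random tree built from $n$ such frames in Proposition~\ref{prop:entropy}. Choose its digits $\bd$ uniformly among those which produce the given fillings. The frames are determined by $\tau$ and the positions of the two ends of the central forest. Hence
\begin{gather*}
H(\tau)\geq nH(s)-O(\log n),\qquad \E\log w(\tau)=n\,\E\log w(s)+O(1),\\
H(\bd\mid\tau)\geq n\big(h+\E\log N_s(a)\big),\qquad H(T\mid\tau)\geq n\big(\min\{h,\chi\}-\varepsilon\big),
\end{gather*}
the last bound holding for infinitely many $n$. Substituting into~\eqref{eq:gibbs} gives $n(\log M(\kappa)-\varepsilon)\leq O(\log n)$ for these $n$. As $\varepsilon$ is arbitrary, $M(\kappa)\leq1$.
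\end{proof}

The ballot estimate that we need must be uniform over step distributions about which we know very little.

\begin{lma}\label{lem:walk}
Let $S_n=X_1+\cdots+X_n$ be a real random walk with i.i.d.\ steps, and suppose that $\PP(X_1=x_0)\geq1/8$ for some $|x_0|>1$. Put $\beta_0^\pm=1$ and
\[
\beta_n^\pm=\E\big[e^{-|S_n|/10};\ \pm S_1\geq0,\ldots,\pm S_n\geq0\big].
\]
Then $\sum_n\beta_n^\pm\leq\sum_n(\beta_n^\pm)^{3/4}\leq C_2$ for an absolute constant $C_2$.
\end{lma}

\begin{proof}
Generate each step by taking $x_0$ with probability exactly $1/8$, and otherwise the next term of an auxiliary i.i.d.\ sequence. Condition on that sequence and let $I$ be an interval of length $1$. For each $k$ there is at most one $l$ such that the first $k$ auxiliary terms and $l$ copies of $x_0$ have their sum in $I$. The probability that exactly $l$ of the first $k+l$ steps are of the first kind is $O((k+1)^{-1/2})$. Therefore $\sum_{n\leq N}\PP(S_n\in I)=O(\sqrt N)$. Summing over unit intervals and over dyadic ranges of $n$,
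\[
\sum_{n\geq1}\frac{(1+n)^{2/5}}{n}\,\E e^{-|S_n|/10}=O(1),
\]
with an absolute constant. The Spitzer--Baxter identity \cite[Section XVIII.3]{Fe} states that, for $|x|<1$,
\[
\sum_{n\geq0}\beta_n^\pm x^n=\exp\Big(\sum_{n\geq1}\frac{x^n}{n}\,\E\big[e^{-|S_n|/10};\ \pm S_n\geq0\big]\Big).
\]
The weight $(1+n)^{2/5}$ is submultiplicative, so expanding the exponential gives $\sum_n(1+n)^{2/5}\beta_n^\pm=O(1)$. By H\"older's inequality,
\[
\sum_n(\beta_n^\pm)^{3/4}\leq\Big(\sum_n(1+n)^{2/5}\beta_n^\pm\Big)^{3/4}\Big(\sum_n(1+n)^{-6/5}\Big)^{1/4}=O(1).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mean}}

Take $\kappa$ from Lemma~\ref{lem:kappa} and put $M=\sum_sW_\kappa(s)\leq1$. Let $\mathcal T$ and $\mathcal F$ be the sums of $W_\kappa(\tau)$ over all trees and all forests, respectively. The frame $s=(\tau',\tau'',j)$ has $W_\kappa(s)=c_j(\kappa)W_\kappa(\tau')W_\kappa(\tau'')$, so
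\[
M=\big(c_2(\kappa)+c_3(\kappa)\big)\mathcal F^2 .
\]
In particular $\mathcal F$ is finite. Since $\mathcal F\geq1$, assumption~\eqref{eq:window} gives $0.85\leq\kappa\leq0.9$.

The value of a concatenation of forests determines the values of its factors. Thus $W_\kappa$ is multiplicative on forests, and $\mathcal F=1/(1-\mathcal T)$. Subadditivity of $x\mapsto x^{\theta/\kappa}$ gives $W_\kappa(1\tau j)\leq c_j(\kappa)W_\kappa(\tau)$ for every forest $\tau$. Hence
\[
\mathcal T\leq\big(c_2(\kappa)+c_3(\kappa)\big)\mathcal F=M/\mathcal F\leq1-\mathcal T .
\]
So $\mathcal T\leq1/2$ and $\mathcal F\leq2$. A forest $\tau$ has at most $Q_\tau$ values, so $W(\tau)\leq W_\kappa(\tau)$ by H\"older's inequality. This proves the first assertion.

Choose a frame $s$ with probability $W_\kappa(s)/M$ and a filling $a$ with law $P_s$, and put
\[
X=X(s,a)=\log\big(Q_sP_s(a)\big).
\]
With probability $\mathcal F^{-2}\geq1/4$ both forests of $s$ are empty, and then $X=\log(q/(m_1m_j))$ for $j=2$ or $j=3$. So Lemma~\ref{lem:walk} applies to the walk with step $X$. The definitions give
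\begin{align}
w(s)N_s(a)^\theta&=W_\kappa(s)\,P_s(a)\,e^{-(1-\kappa)X},\label{eq:outer}\\
w(s)^{4/3}Q_s^{1/3}N_s(a)^{4\theta/3}&=W_\kappa(s)^{4/3}\,P_s(a)\,e^{(4\kappa/3-1)X}.\label{eq:inner}
\end{align}
Both $1-\kappa$ and $4\kappa/3-1$ are at least $1/10$.

A tree $\tau$ has $|\tau|-1$ gaps between consecutive letters. A tree with a marked gap is the same thing as a sequence of $n\geq1$ frames nested around the empty forest, where $n$ is the height of the prefix ending at the gap. Writing $\tau(s_1,\ldots,s_n)$ for the resulting tree,
\begin{equation}\label{eq:marked}
\sum_{\tau\text{ tree}}(|\tau|-1)W(\tau)=\sum_{n\geq1}\ \sum_{s_1,\ldots,s_n}W\big(\tau(s_1,\ldots,s_n)\big).
\end{equation}

Fix $\tau=\tau(s_1,\ldots,s_n)$. For fillings $a_1,\ldots,a_n$ write $X_i=X(s_i,a_i)$ and $N_i=N_{s_i}(a_i)$. For $0\leq k\leq n$ let
\begin{align*}
\mathcal A_k&=\{(a_1,\ldots,a_k): X_i+\cdots+X_k\geq0\text{ for all }1\leq i\leq k\},\\
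\mathcal B_k&=\{(a_{k+1},\ldots,a_n): X_{k+1}+\cdots+X_i\leq0\text{ for all }k<i\leq n\}.
\end{align*}
Every sequence of fillings lies in some $\mathcal A_k\times\mathcal B_k$, namely for $k$ maximising $X_1+\cdots+X_k$. Its value is determined by $a_1,\ldots,a_k$ and the value $T_0$ of the inner $n-k$ frames. Let $N^{(k)}(T_0)$ be the sum of $\prod_{i>k}N_i$ over the elements of $\mathcal B_k$ with value $T_0$. By subadditivity of $x\mapsto x^\theta$,
\[
\sum_TN_\tau(T)^\theta\leq\sum_{k=0}^n\Big(\sum_{\mathcal A_k}\prod_{i\leq k}N_i^\theta\Big)\sum_{T_0}N^{(k)}(T_0)^\theta .
\]
There are at most $\prod_{i>k}Q_{s_i}$ values $T_0$. H\"older's inequality, followed by subadditivity of $x\mapsto x^{4\theta/3}$, gives
\[
\sum_{T_0}N^{(k)}(T_0)^\theta\leq\Big(\sum_{\mathcal B_k}\prod_{i>k}Q_{s_i}^{1/3}N_i^{4\theta/3}\Big)^{3/4}.
\]
Multiply by $w(\tau)=\prod_iw(s_i)$ and use~\eqref{eq:outer} and~\eqref{eq:inner}. With $\E'$ denoting expectation over independent fillings with laws $P_{s_i}$, we obtain
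\[
W(\tau)\leq\prod_{i=1}^nW_\kappa(s_i)\sum_{k=0}^n\E'\big[e^{-|X_1+\cdots+X_k|/10};\mathcal A_k\big]\Big(\E'\big[e^{-|X_{k+1}+\cdots+X_n|/10};\mathcal B_k\big]\Big)^{3/4}.
\]
Now sum over the frames, using $W_\kappa(s)\leq W_\kappa(s)/M$. Reverse the order of the steps in the first factor and apply Jensen's inequality to the second. This shows that~\eqref{eq:marked} is at most
\[
\sum_{n\geq1}\sum_{k=0}^n\beta_k^+\,(\beta^-_{n-k})^{3/4}\leq C_2^2 .
\]
The second assertion follows with $C_0=C_2^2+1$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix $\eta<\min\{1/100,\,1/(20(1+C_0))\}$. In this section $o(1)$ denotes a quantity which tends to $0$ as $p\to\infty$, uniformly over all the measures involved.

\subsection{From measures to laws on blocks}

We use two known results. The first is the Ledrappier--Young formula of Feng and Hu \cite[Theorems 2.8 and 2.11]{FH}. Let $\nu=\mu\circ\pi^{-1}$ be an ergodic measure on a carpet with the SSC, with horizontal and vertical Lyapunov exponents $0<\chi_1<\chi_2$. Let $\Pi$ be the projection onto the horizontal axis. Then $\nu$ and $\Pi\nu$ are exact dimensional, and
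\begin{equation}\label{eq:LY}
\dim_{\mathrm H}\nu=\frac{h(\mu)}{\chi_2}+\Big(1-\frac{\chi_1}{\chi_2}\Big)\dim_{\mathrm H}\Pi\nu ,
\end{equation}
where $h(\mu)$ is the entropy of $\mu$.

The second is due to Hochman \cite[Theorem 1.1 and Lemma 5.10]{Ho}. Suppose that finitely many contracting similarities of $\mathbb R$ have algebraic coefficients and freely generate a free semigroup. Then each associated self-similar measure has dimension equal to the minimum of $1$ and the entropy of its weights divided by its Lyapunov exponent.

Let $\mathcal P$ be the set of probability laws on blocks with finite mean length. For $\sP\in\mathcal P$, let $h(\sP)$ be the entropy of the block and $g(\sP)=H(\tau,T)$ the entropy of its shape and value. Both are finite, since the blocks form a prefix code. Let $\chi_1(\sP)$ and $\chi_2(\sP)$ be the expectations of minus the logarithms of the horizontal and vertical contraction ratios of the block. Define
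\begin{equation}\label{eq:Delta}
\Delta(\sP)=\frac{h(\sP)}{\chi_2(\sP)}+\Big(\frac1{\chi_1(\sP)}-\frac1{\chi_2(\sP)}\Big)\min\{g(\sP),\chi_1(\sP)\}
\end{equation}
and $\Delta^*=\sup_{\sP\in\mathcal P}\Delta(\sP)$.

Each ergodic measure has a vector $\bt=(t_1,t_2,t_3)$ of frequencies of the three types. For $\sP\in\mathcal P$, let $t_j$ be the expected number of letters of type $j$ divided by $\E|\tau|$. Put $\rho(\bt)=t_2+t_3-t_1$. Since trees have height $0$, every $\sP\in\mathcal P$ satisfies
\begin{equation}\label{eq:rho}
\rho(\bt)=\frac{\sP(\tau\text{ is not a tree})}{\E|\tau|}.
\end{equation}

\begin{lma}\label{lem:transfer}
There are ergodic measures on $F$ with dimension arbitrarily close to $\Delta^*$. Every ergodic measure $\nu$ with $\rho(\bt)>0$ satisfies $\dim_{\mathrm H}\nu\leq\Delta(\sP)$ for some $\sP\in\mathcal P$.
\end{lma}

\begin{proof}
If $\sP$ is conditioned on $|\tau|\leq n$, then all four quantities in~\eqref{eq:Delta} converge as $n\to\infty$. So $\Delta^*$ is a supremum over finitely supported laws. Such a law defines a self-affine measure for a finite subsystem with the SSC. By Lemma~\ref{lem:values}(2) and Hochman's theorem, its projection has dimension $\min\{1,g(\sP)/\chi_1(\sP)\}$. By~\eqref{eq:LY}, the measure itself has dimension $\Delta(\sP)$. The stationary version of the sequence of independent blocks is an ergodic measure on $\Sigma$. Its image under $\pi$ is a finite convex combination of invertible affine images of this self-affine measure, and so it has the same dimension.

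For the second statement, extend $\mu$ to two-sided sequences $(i_k)_{k\in\mathbb Z}$. Let $\Omega$ be the set of sequences for which every word $i_{-k}\ldots i_0$, $k\geq0$, has a shape of height at most $0$. These heights tend to $-\infty$ almost surely, so almost every orbit visits $\Omega$, and $\mu(\Omega)>0$. For almost every sequence in $\Omega$, the first return time $r$ is exactly the integer for which $i_1\ldots i_r$ is a block. Let $\sP$ be the law of this block under $\mu(\,\cdot\mid\Omega)$.

By Kac's formula, $\sP\in\mathcal P$ and the Lyapunov exponents of $\mu$ are $\mu(\Omega)\chi_1(\sP)$ and $\mu(\Omega)\chi_2(\sP)$. The successive blocks generate the induced system, so Abramov's formula gives $h(\mu)\leq\mu(\Omega)h(\sP)$.

Now apply the ergodic theorem for the induced system to minus the logarithm of the probability of $(\tau,T)$. For almost every sequence in $\Omega$ and all large $n$, the shapes and values of the first $n$ blocks lie in a fixed set of at most $e^{n(g(\sP)+\varepsilon)}$ possibilities. Moreover, their horizontal contraction is at most $e^{-n(\chi_1(\sP)-\varepsilon)}$. By Lemma~\ref{lem:values}(2), $\Pi\nu$ gives positive mass to a set of Hausdorff dimension at most $g(\sP)/\chi_1(\sP)$. Since $\Pi\nu$ is exact dimensional, \eqref{eq:LY} gives $\dim_{\mathrm H}\nu\leq\Delta(\sP)$.
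\end{proof}

\subsection{Locating a maximiser}

Regard $e,z,\sigma,b,\ell$ as linear functions of the probability vector $\bt$, so that $e=\sum_jt_je_j$, and so on. Note that $z=1-\rho/10$. Put
\[
\Delta_0(\bt)=\frac{e+\ell}{b}+\Big(1-\frac1b\Big)\min\{e,z\}.
\]
Substituting~\eqref{eq:ell} and $b=4(2-z)$, and writing $\sigma^\pm=\max\{\pm\sigma,0\}$, we find
\[
\Delta_0(\bt)=\frac32-2\eta-\frac{(z-1+\eta)^2}{2-z}-\Big(1-\frac7{2b}\Big)\sigma^+-\frac5{2b}\,\sigma^- .
\]
Since $b\geq3.6$, the maximum of $\Delta_0$ is $3/2-2\eta$. It is attained only when $\sigma=0$ and $z=1-\eta$, that is, at
\[
\bt^*=(1-10\eta)\big(\tfrac12,\tfrac14,\tfrac14\big)+10\eta\,(0,0,1),\qquad\text{where }\rho(\bt^*)=10\eta .
\]

\begin{lma}\label{lem:locate}
We have $\Delta^*=3/2-2\eta+o(1)$. For large $p$, every ergodic measure with $\rho(\bt)\leq0$ has dimension less than $\Delta^*$. If $\sP\in\mathcal P$ satisfies $\Delta(\sP)=\Delta^*$, then $\bt=\bt^*+o(1)$ and
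\begin{gather*}
\theta\coloneqq\frac{\chi_1(\sP)}{\chi_2(\sP)}=\frac1{4(1+\eta)}+o(1),\qquad
\alpha\coloneqq\frac{g(\sP)}{\chi_1(\sP)}=1-\eta+o(1),\\
\gamma\coloneqq\frac{h(\sP)-g(\sP)}{\chi_2(\sP)}=\frac12-\eta+o(1).
\end{gather*}
\end{lma}

\begin{proof}
For $\sP\in\mathcal P$ put $Z=\E|\tau|\log p$. The block shapes form a prefix code on three letters, so $H(\tau)\leq\E|\tau|\log3$. A tree has at most $q^{|\tau|/2}$ values, and a one-letter block has at most $p^{0.9}$. Also, no shape has more values than digit strings. Using~\eqref{eq:rho}, we get
\begin{equation}\label{eq:crude}
\begin{aligned}
\chi_1(\sP)/Z&=1+o(1),&\qquad h(\sP)/Z&\leq e+\ell+o(1),\\
\chi_2(\sP)/Z&=b+o(1),& g(\sP)/Z&\leq\min\{e,z\}+o(1).
\end{aligned}
\end{equation}
Hence $\Delta(\sP)\leq\Delta_0(\bt)+o(1)$.

For the lower bound, apply Proposition~\ref{prop:entropy} with $\varepsilon=1$ to frames with empty forests, with $j$ uniform in $\{2,3\}$ and with uniform digits. Both $h$ and $\chi$ are then $(2+o(1))\log p$. We obtain a random tree of length $2n+O(1)$ whose value has entropy at least $(2-o(1))n\log p$ given its shape. Let $\sP$ choose either this tree or a single letter of type $3$ with a uniform digit, with probabilities in the ratio $(1-10\eta):20\eta n$. Choose the third coordinates $c$ of all letters uniformly and independently. If $n$ is large enough in terms of $p$, then $\bt=\bt^*+o(1)$, and both inequalities in~\eqref{eq:crude} are equalities up to $o(1)$. This proves the first statement.

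For any ergodic measure we have $h(\mu)\leq(e+\ell+o(1))\log p$. The horizontal part of $f_i$ depends only on the type and digit of $i$, so also $\dim_{\mathrm H}\Pi\nu\leq\min\{e,1\}+o(1)$. If $\rho(\bt)\leq0$, then $z\geq1$, and~\eqref{eq:LY} gives $\dim_{\mathrm H}\nu\leq\Delta_0(\bt)+o(1)$. On the set $\{z\geq1\}$ we have $\Delta_0\leq3/2-2\eta-\eta^2$. This proves the second statement.

Finally, suppose that $\Delta(\sP)=\Delta^*$. Since $\bt^*$ is the unique maximiser of the continuous function $\Delta_0$, we have $\bt=\bt^*+o(1)$. Both inequalities in~\eqref{eq:crude} must then be equalities up to $o(1)$. At $\bt^*$ we have $e=z=1-\eta$, $b=4(1+\eta)$ and $\ell/b=1/2-\eta$, which gives the three limits.
\end{proof}

\subsection{There is no maximiser}

By Lemmas~\ref{lem:transfer} and~\ref{lem:locate}, the following proposition shows that every ergodic measure has dimension less than $\Delta^*$, while dimensions arbitrarily close to $\Delta^*$ occur. It therefore completes the proof of Theorem~\ref{thm:main}.

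\begin{prop}
If $p$ is large enough, then $\Delta(\sP)<\Delta^*$ for all $\sP\in\mathcal P$.
\end{prop}

\begin{proof}
Suppose that $\Delta(\sP)=\Delta^*$, and let $\theta,\alpha,\gamma$ be as in Lemma~\ref{lem:locate}. Consider the right hand side of~\eqref{eq:Delta} as a function of $(h,g,\chi_1,\chi_2)$. It is non-decreasing in $h$ and $g$. Since $\alpha<1$, it is smooth near the point given by $\sP$. Its differential there is $1/\chi_1(\sP)$ times the linear form
\[
\Lambda=\theta h+(1-\theta)g-\alpha\chi_1-\theta\gamma\chi_2,
\]
and $\Lambda(\sP)=0$. On $\mathcal P$, the functions $h,g$ are concave and $\chi_1,\chi_2$ are affine. Comparing $\sP$ with $(1-\varepsilon)\sP+\varepsilon\sP'$ for small $\varepsilon$ therefore shows that
\begin{equation}\label{eq:firstorder}
\Lambda(\sP')\leq0=\Lambda(\sP)\qquad\text{for all }\sP'\in\mathcal P .
\end{equation}

Define $W$ by~\eqref{eq:W}, with this $\theta$ and with
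\[
w_j=n_j^\theta\,\big(\lambda_j^{(1)}\big)^\alpha\big(\lambda_j^{(2)}\big)^{\theta\gamma}.
\]
For any $\sP'\in\mathcal P$, the number $\Lambda(\sP')$ is at most the left hand side of~\eqref{eq:gibbs}. Equality holds if the third coordinates of the letters are uniform and independent, given the shape and digits. Using the equality cases of~\eqref{eq:gibbs} on finite sets of shapes, we deduce from~\eqref{eq:firstorder} that the sum of $W$ over all block shapes is at most $1$. As $\Lambda(\sP)=0$, equality must then hold throughout~\eqref{eq:gibbs} for $\sP$. Thus the sum equals $1$, and under $\sP$ each block shape $\tau$ has probability exactly $W(\tau)$.

Put $\kappa^*=7/(8(1+\eta))$, which lies in $[0.86,0.88]$. By Lemma~\ref{lem:locate} and~\eqref{eq:ell},
\[
\log_pw_j=\frac{\ell_j-(\frac12-\eta)b_j}{4(1+\eta)}-(1-\eta)+o(1)=-z_j+\kappa^*\sigma_j+o(1).
\]
For $j=2,3$ we have $z_1+z_j=2$, and hence, uniformly for $\kappa\in[0,1]$,
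\[
\log_pc_j(\kappa)=(\kappa^*-\kappa)(\sigma_1+\sigma_j)+o(1).
\]
Since $\sigma_1+\sigma_2=0.1$ and $\sigma_1+\sigma_3=-0.1$, condition~\eqref{eq:window} holds for large $p$. Also $\theta\leq1/2$. So Proposition~\ref{prop:mean} applies and gives
\[
\sP(\tau\text{ is not a tree})\geq\tfrac12\qquad\text{and}\qquad\E|\tau|\leq1+C_0 .
\]
By~\eqref{eq:rho} and Lemma~\ref{lem:locate},
\[
\frac1{2(1+C_0)}\leq\rho(\bt)=10\eta+o(1).
\]
For large $p$ this contradicts the choice of $\eta$.
\end{proof}

\end{document}
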